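\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cl}{\mathrm{sc}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[The sharp CLR inequality]{The sharp CLR inequality in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the optimal constant in the Cwikel--Lieb--Rozenblum inequality in dimensions three and four. It is given by the Sobolev constant, as conjectured by Lieb and Thirring, and it is the same for operator-valued potentials. We prove the analogous result for $(-\Delta)^s$ when $d\leq 3$ and $d/6\leq s\leq d/4$. In all these cases we obtain the sharp form of Cwikel's estimate for $f(X)(-\Delta)^{-s/2}$. For $d\geq5$ we prove the CLR inequality with three times the semi-classical constant.
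\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Cwikel's theorem \cite{Cw} controls the singular values of $f(X)g(-i\nabla)$ by an $L_q$ norm of $f$ and a weak $L_q$ norm of $g$. Its most important instance is $g(\xi)=|\xi|^{-s}$ with $0<s<d/2$. In that case it is equivalent to the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cw,Li1,Ro}
\begin{equation}
\label{eq:clr}
N(0,(-\Delta)^s+V) \leq L_{d,s} \int_{\R^d} V(x)_-^{d/2s}\,dx
\end{equation}
for the number of negative eigenvalues of a Schr\"odinger operator in $L_2(\R^d)$. We let $L_{d,s}$ be the optimal constant. Weyl's law and potentials with a single bound state show, respectively, that $L_{d,s}$ is at least
\begin{equation}
\label{eq:constants}
L^\cl_d = \frac{|\{\xi\in\R^d:|\xi|<1\}|}{(2\pi)^{d}}
\qquad\text{and}\qquad
L^{(1)}_{d,s} = \frac{1}{|\Sph^d|}\left(\frac{\Gamma(d/2-s)}{\Gamma(d/2+s)}\right)^{d/2s} .
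\end{equation}
The second number is a power of the sharp Sobolev constant \cite{Li2}. Lieb and Thirring \cite{LiTh} conjectured that $L_{d,1}$ is the larger of the two. Glaser, Grosse and Martin \cite{GlGrMa} disproved this for $d\geq7$ and confirmed it for radial potentials in $d=4$. To our knowledge, $L_{d,s}$ has not been determined for any pair $(d,s)$.

Frank \cite{Fr}, building on work of Rumin \cite{Ru}, found a short proof of Cwikel's theorem and of \eqref{eq:clr} with good constants, which also covers operator-valued potentials (treated earlier in \cite{Hu,FrLiSe}). His constants were improved by Hundertmark, Kunstmann, Ried and Vugalter \cite{HuKuRiVu}, whose method was then optimized by Carvalho Corso and Ried \cite{CaRi}. For scalar potentials and $s=1$, $d=3,4$, the best constants have remained those of Lieb \cite{Li1} from 1976.

Our main result is that $L_{d,1}=L_{d,1}^{(1)}$ for $d=3$ and $d=4$, also for operator-valued potentials (Theorem \ref{main}). In Section \ref{sec:gen} we prove the same equality for a range of fractional powers, which includes $\sqrt{-\Delta}$ in $d=2,3$, and we draw a consequence for $d\geq5$. The table lists upper bounds on the constant in units of $L_d^\cl$. The first three entries of its last column are optimal.
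\begin{center}
\medskip
\begin{tabular}{c|c|c|c|c}
$(d,s)$ & \cite{Fr}, scalar & best known, scalar & best known, op.-valued & here\\ \hline
$(3,1)$ & $11.62$ & $6.869$ \cite{Li1} & $7.517$ \cite{CaRi} & $8/\sqrt3\approx4.619$\\
$(4,1)$ & $12$ & $6.034$ \cite{Li1} & $6.283$ \cite{CaRi} & $3$\\
$(3,\frac12)$ & $13.5$ & $5.703$ \cite{CaRi} & $5.703$ \cite{CaRi} & $3$\\
$(5,1)$ & $12.78$ & $5.888$ \cite{CaRi} & $5.888$ \cite{CaRi} & $3$
\end{tabular}
\medskip
\end{center}
We do not determine $L_{d,1}$ for $d\geq5$, and we do not treat non-homogeneous symbols $g$; see Section \ref{sec:concl}.

The Lieb--Thirring conjecture for positive moments of the eigenvalues has seen much progress recently. The remaining one-dimensional cases were settled by Read and Schulz \cite{ReSc} and by OpenAI \cite{OA1,OA2}, and Frank and Ivanisvili \cite{FrIv} proved it for small exponents in two dimensions. Our argument does not use these results. Like Frank, Gontier and Lewin \cite{FrGoLe}, we minimize the norm of the potential among potentials with a given number $N$ of bound states. The new point is to allow matrix potentials in this problem, even if one is only interested in scalar ones.

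We end this introduction with an outline of the proof. Suppose that $-\Delta-W\leq0$ on the span of $N$ functions, which we take as the columns of a matrix $U$. For a constant $N\times N$ matrix $A$ let $\Phi=UA$, and consider the $N\times N$ potential $W'=(\Phi^*\Phi)^{2/(d-2)}$, which acts on the \emph{rows} of $\Phi$. If $-\Delta-W'\geq0$, then
$$
\int\tr (W')^{d/2}=\int\tr \Phi W'\Phi^* \leq\int\tr\nabla\Phi^*\cdot\nabla\Phi\leq\int\tr\Phi^*W\Phi \,,
$$
and H\"older's inequality shows that the $L_{d/2}$ norm of $W'$ is at most that of $W$. For $d\leq4$, ground states of positive matrix potentials do not vanish anywhere. Together with Brouwer's theorem, this lets us choose $A$ such that $-\Delta-W'$ is non-negative \emph{and} has $N$ zero modes. For a minimizing $W$ all the inequalities above become equalities, and it follows that $|\Phi|$ is a positive definite matrix solution of the Yamabe equation. Such solutions are controlled by a matrix version of Obata's identity, in which the commutator terms have the right sign. To avoid questions of compactness we carry out this argument on the sphere with a subcritical exponent.

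%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The sharp CLR inequality}\label{sec:main}

Throughout, $\mathcal G$ is a separable Hilbert space and $\tr$ is the trace in $\mathcal G$ or in $\C^m$. By an operator-valued potential we mean a measurable function $V$ on $\R^d$ with values in the compact self-adjoint operators on $\mathcal G$. We understand $N(0,(-\Delta)^s+V)$ as the maximal dimension of a subspace of $H^s(\R^d,\mathcal G)$ on which the quadratic form is negative definite.

\begin{theorem}
\label{main}
Let $d=3$ or $d=4$. Then for every operator-valued potential $V$,
$$
N(0,-\Delta+V)\leq L^{(1)}_{d,1}\int_{\R^d}\tr V(x)_-^{d/2}\,dx \,,
\qquad
L^{(1)}_{3,1}=\frac{4}{3\sqrt3\,\pi^2}\,,\quad L^{(1)}_{4,1}=\frac{3}{32\pi^2}\,.
$$
The constant is optimal, already for $\mathcal G=\C$.
\end{theorem}

We first record the equivalent statement about singular values. For a compact operator $K$, let $n(\kappa,K)$ be the number of singular values larger than $\kappa$, and let $\|K\|_{d,w}^d=\sup_{\kappa>0}\kappa^d\, n(\kappa,K)$.

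\begin{corollary}[Sharp form of Cwikel's estimate]
\label{cwikel}
Let $d=3$ or $d=4$, and let $f$ be a measurable function on $\R^d$ with values in the compact operators on $\mathcal G$. Then, with optimal constant,
$$
\big\|f(X)(-\Delta)^{-1/2}\big\|_{d,w}^d\leq L^{(1)}_{d,1}\int_{\R^d}\tr|f(x)|^d\,dx \,.
$$
\end{corollary}

\begin{proof}
By the Birman--Schwinger principle, $n(\kappa,f(X)(-\Delta)^{-1/2})$ is equal to $N(0,-\Delta-\kappa^{-2}f^*f)$.
\end{proof}

Most of the proof of Theorem \ref{main} works for fractional powers too. Up to and including Proposition \ref{positive} we only assume that
\begin{equation}
\label{eq:range}
0<s\leq1\ \text{ and }\ 0<d-2s<2\,,\qquad\text{or}\qquad (d,s)=(4,1)\,,
\end{equation}
and we write
$$
\lambda=d-2s\,,\qquad p=\frac d{2s}\,,\qquad \alpha=\frac{\Gamma(d/2+s)}{\Gamma(d/2-s)}\,.
$$

We recall the standard passage to the sphere; see \cite{Li2,Be}. Let $P$ be the operator on $\Sph^d$ that multiplies spherical harmonics of degree $\ell$ by $\Gamma(\ell+d/2+s)/\Gamma(\ell+d/2-s)$. Thus $P1=\alpha$, and $P=-\Delta_{\Sph^d}+d(d-2)/4$ if $s=1$. Let $\mathcal S:\R^d\to\Sph^d\setminus\{\omega_0\}$ be the inverse stereographic projection with an arbitrary pole $\omega_0$. For a function $u$ and a potential $W$ on $\Sph^d$ we put
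$$
\tilde u=J^{\lambda/2}\,u\circ\mathcal S\,,\qquad W^\flat=J^{2s}\,W\circ\mathcal S\,,\qquad J(x)=\frac{2}{1+|x|^2}\,.
$$
Then $u\mapsto\tilde u$ maps $H^s(\Sph^d)$ onto $\dot H^s(\R^d)$, and
\begin{gather*}
(-\Delta)^s\tilde u=J^{2s}\,\widetilde{Pu}\,,\qquad
\E(u):=\langle u,Pu\rangle=\|(-\Delta)^{s/2}\tilde u\|^2\,,\\
\int_{\R^d}\tilde u^*W^\flat\tilde u\,dx=\int_{\Sph^d}u^*Wu\,d\omega\,,\qquad
\int_{\R^d}\tr(W^\flat)^p\,dx=\int_{\Sph^d}\tr W^p\,d\omega \,.
\end{gather*}
The operators $G=P^{-1}$ and $(-\Delta)^{-s}$ have the kernels $c\,|\omega-\eta|^{-\lambda}$ and $c\,|x-y|^{-\lambda}$, with the same $c>0$. By Young's inequality,
\begin{equation}
\label{eq:smoothing}
G:L_a\to L_b\ \text{ if }\ 0\leq\tfrac1a-\tfrac1b<\tfrac1p\,,\qquad G:L_a\to C(\Sph^d)\ \text{ if }\ a>p \,.
\end{equation}

For vector- or matrix-valued $u$ we let $\E(u)$ be the sum over all entries. Since $P$ is real, $\E(u^*)=\E(u)$. We write $|\Phi|=(\Phi^*\Phi)^{1/2}$ and $\|W\|_r^r=\int_{\Sph^d}\tr|W|^r$.

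Let $r>p$ and $r'=r/(r-1)$. For $0\leq W\in L_r(\Sph^d,\C^{m\times m})$ let $\mu_1(W)\geq\mu_2(W)\geq\ldots$ be the eigenvalues of the compact operator $G^{1/2}WG^{1/2}$, or equivalently of $W^{1/2}GW^{1/2}$. Then $\mu_1(W)\leq1$ means that $\int u^*Wu\leq\E(u)$ for all $u$, and $\mu_N(W)\geq1$ means that the opposite inequality holds on an $N$-dimensional subspace.

The embedding $H^s(\Sph^d)\subset L_{2r'}(\Sph^d)$ is compact, so products of two elements of the unit ball of $H^s$ form a relatively compact subset of $L_{r'}$. Hence, if $W_n\rightharpoonup W$ weakly in $L_r$, then $G^{1/2}W_nG^{1/2}\to G^{1/2}WG^{1/2}$ in norm, and
\begin{equation}
\label{eq:weakcont}
\mu_k(W_n)\to\mu_k(W)\qquad\text{for every }k \,.
\end{equation}

\begin{lemma}[Subcritical formulation]
\label{sphere}
Assume that for all $r>p$ close enough to $p$, all $m,N\geq1$ and all $0\leq W\in L_r(\Sph^d,\C^{m\times m})$,
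\begin{equation}
\label{eq:goal}
\mu_N(W)\geq1\quad\text{implies}\quad\|W\|_r^r\geq N\alpha^r|\Sph^d| \,.
\end{equation}
Then $N(0,(-\Delta)^s+V)\leq L^{(1)}_{d,s}\int\tr V_-^p\,dx$ for every operator-valued potential $V$. No smaller constant works for $\mathcal G=\C$.
\end{lemma}

\begin{proof}
We may assume that $\int\tr V_-^p<\infty$, so that the form of $V_-$ is continuous on $H^s$. Let $N\leq N(0,(-\Delta)^s+V)$ be finite. By density, $(-\Delta)^s-V_-$ is negative definite on an $N$-dimensional subspace of $C_c^\infty(\R^d,\Pi\mathcal G)$ for some finite rank projection $\Pi$. This remains true if $V_-$ is replaced by
$$
V_R=\chi_{\{|x|\leq R,\ \|V_-(x)\|\leq R\}}\,\Pi V_-\Pi
$$
with $R$ large, and $\tr V_R^p\leq\tr V_-^p$ by the min-max principle. Now $V_R=W^\flat$ for a bounded $W$ with $\mu_N(W)\geq1$. Letting $r\downarrow p$ in \eqref{eq:goal} gives $\int\tr V_R^p\geq N\alpha^p|\Sph^d|=N/L^{(1)}_{d,s}$.

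For the last assertion take $V=-(1+\epsilon)\alpha J^{2s}$, which corresponds to the constant potential $W=(1+\epsilon)\alpha$. It has a negative eigenvalue, and $\int V_-^p=(1+\epsilon)^p/L^{(1)}_{d,s}$.
\end{proof}

The next lemma replaces the positivity of the ground state of a scalar potential. It is here that the condition $d-2s\leq2$ enters. (Conjugation by plane waves is used in a related way in \cite[Section 3]{FrIv}.)

\begin{lemma}[Ground states do not vanish]
\label{nonvanishing}
Let $W$ be a continuous function on $\Sph^d$ with values in the positive definite $n\times n$ matrices, and assume that $\mu_1(W)\leq1$. Then every solution $0\not\equiv u\in H^s(\Sph^d,\C^n)$ of $Pu=Wu$ is continuous and vanishes nowhere. In particular, the space of solutions has dimension at most $n$.
\end{lemma}

\begin{proof}
Continuity follows from $u=GWu$ by iterating \eqref{eq:smoothing}. Fix $\omega_0\in\Sph^d$ and use it as the pole. Let $v=\tilde u$ and $F=W^\flat v$. Then $v=(-\Delta)^{-s}F$, $|v|\leq CJ^{\lambda/2}$ and $|F|\leq CJ^{d-\lambda/2}$. In particular $F\in L_1(\R^d)$. Since $|\omega_0-\mathcal S(y)|^2=2J(y)$,
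$$
u(\omega_0)=(GWu)(\omega_0)=2^{-\lambda/2}c\int_{\R^d}F\,dy \,.
$$
So we have to show that $\int F\neq0$.

The function $k(x,y)=c\,|x-y|^{-\lambda}F(x)^*F(y)$ is integrable on $\R^d\times\R^d$. It satisfies $k(y,x)=\overline{k(x,y)}$ and $\int k(x,y)\,dy=(v^*W^\flat v)(x)$. By assumption, the operator $K=(W^\flat)^{1/2}(-\Delta)^{-s}(W^\flat)^{1/2}$ satisfies $K\leq1$. Let $\phi=(W^\flat)^{1/2}v$, and let $\chi$ be a real function with $\iint\chi(x)^2|k(x,y)|\,dx\,dy<\infty$. Then
\begin{equation}
\label{eq:ims}
0\leq\langle\chi\phi,(1-K)\chi\phi\rangle=\frac12\iint(\chi(x)-\chi(y))^2\,k(x,y)\,dx\,dy \,.
\end{equation}

Assume first that $\lambda<2$. Adding \eqref{eq:ims} for $\chi=\cos(\xi\cdot x)$ and $\chi=\sin(\xi\cdot x)$ we find
$$
\Theta(\xi):=\iint\big(1-\cos(\xi\cdot(x-y))\big)\,k(x,y)\,dx\,dy\geq0\qquad\text{for all }\xi\in\R^d \,.
$$
By the Riemann--Lebesgue lemma, $\Theta(\xi)\to\int v^*W^\flat v>0$ as $|\xi|\to\infty$. Moreover, $\int(1-\cos(\xi\cdot z))|\xi|^{-d-\lambda}d\xi=c'|z|^\lambda$ with $0<c'<\infty$. Since $F\in L_1$, Fubini's theorem applies and gives
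$$
c\,c'\,\Big|\int F\,dx\Big|^2=\int\Theta(\xi)\,|\xi|^{-d-\lambda}\,d\xi>0 \,.
$$

Now let $(d,s)=(4,1)$. Then $\int|k(x,y)|\,dy\leq CJ(x)^4$, so we may take $\chi=x_i$ in \eqref{eq:ims}. Summing over $i$ gives
$$
\sum_{i=1}^4\langle x_i\phi,(1-K)x_i\phi\rangle=\frac c2\,\Big|\int F\,dx\Big|^2 .
$$
If $\int F=0$, then $Kx_i\phi=x_i\phi$ for all $i$. Since $W^\flat$ is invertible, this says that $(-\Delta)^{-1}(x_iF)=x_iv$. Hence $x_iF=-\Delta(x_iv)=x_iF-2\partial_iv$. Thus $v$ is constant and therefore zero, a contradiction.

The bound on the dimension follows because $u\mapsto u(\omega_0)$ is injective.
\end{proof}

Our next step is to choose a good basis of a given space of functions. This is in the spirit of Lewis' change of density \cite{Le}, but the normalization is a spectral one.

\begin{lemma}[Balancing]
\label{balance}
Let $\beta>0$ and let $\rho$ be a continuous function on $\Sph^d$ with values in the positive definite $N\times N$ matrices. Then there is a constant matrix $A\geq0$ such that
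$$
\mu_1\big((A\rho A)^\beta\big)=\mu_N\big((A\rho A)^\beta\big)=1 \,.
$$
\end{lemma}

\begin{proof}
For $A$ in the compact convex set $\mathcal D=\{A\geq0:\tr A=1\}$ let
$$
W_A=\frac{(A\rho A)^\beta}{\mu_1((A\rho A)^\beta)}\,,\qquad K_A=W_A^{1/2}GW_A^{1/2}\,.
$$
The function $W_A^{1/2}$ depends continuously on $A$ in the supremum norm. At every point it vanishes on $\ker A$ and is positive definite on $\ran A$. By scaling it suffices to find $A\in\mathcal D$ with $\mu_N(W_A)=1$. Suppose there is none. Then by compactness there is a $\delta>0$ with $\mu_N(W_A)\leq1-\delta$ for all $A\in\mathcal D$. Choose a continuous function $\theta\geq0$ on $[0,1]$ which vanishes on $[0,1-\delta]$ and has $\theta(1)=1$.

By \eqref{eq:smoothing} there is an $n\geq1$ such that $K_A^n$ is bounded from $L_2(\Sph^d,\C^N)$ to $C(\Sph^d,\C^N)$ and depends continuously on $A$ in this norm. We fix $\omega_0\in\Sph^d$ and define
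$$
T_A:L_2(\Sph^d,\C^N)\to\C^N,\quad T_A\phi=(K_A^n\phi)(\omega_0)\,,\qquad Y_A=T_A\,\theta(K_A)\,T_A^* \,.
$$
The $N\times N$ matrix $Y_A\geq0$ depends continuously on $A$. It vanishes on $\ker A$, because $\ran T_A\subset\ran A$. Its rank is less than $N$, because this is true of $\theta(K_A)$.

We claim that $Y_A\neq0$. Take $\phi$ with $K_A\phi=\phi$ and $\|\phi\|=1$. Then $u=GW_A^{1/2}\phi$ is a non-trivial solution of $Pu=W_Au$ with values in $\ran A$. Lemma \ref{nonvanishing}, applied in the space $\ran A$, gives $T_A\phi=W_A(\omega_0)^{1/2}u(\omega_0)\neq0$. Since $\theta(K_A)\geq|\phi\rangle\langle\phi|$, the claim follows.

The Hermitian matrix
$$
M_A=A+\frac1N\,I-\frac{Y_A}{\tr Y_A}
$$
has trace one. Hence $A\mapsto(M_A)_+/\tr(M_A)_+$ is a continuous map of $\mathcal D$ into itself, and by Brouwer's theorem it has a fixed point $A$. If $Ae=0$, then $M_Ae=e/N$, so $(M_A)_+e=e/N$, and the fixed point equation forces $e=0$. Therefore $A$ and $(M_A)_+$ are invertible. This implies $(M_A)_+=M_A$, and so $A=M_A$. But then $Y_A$ is a positive multiple of $I$, although its rank is less than $N$.
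\end{proof}

Given $N\geq1$ and $r>p$ we let
$$
\mathcal M=\big\{0\leq W\in L_r(\Sph^d,\C^{N\times N}):\ \mu_1(W)=\mu_N(W)=1\big\}\,.
$$
This set contains $\alpha I$, and it is weakly sequentially closed by \eqref{eq:weakcont}.

\begin{lemma}[Transposition]
\label{transpose}
Let $0\leq W\in L_r(\Sph^d,\C^{m\times m})$ with $\mu_N(W)\geq1$. Then there is a $\Phi\in H^s(\Sph^d,\C^{m\times N})$ such that $W'=|\Phi|^{2r'-2}$ belongs to $\mathcal M$ and
\begin{equation}
\label{eq:chain}
\|W'\|_r^r\leq\E(\Phi)\leq\int_{\Sph^d}\tr\Phi^*W\Phi\leq\|W\|_r\,\|W'\|_r^{r-1} \,.
\end{equation}
In particular, $\|W'\|_r\leq\|W\|_r$.
\end{lemma}

\begin{proof}
Let the columns of $U\in H^s(\Sph^d,\C^{m\times N})$ be a basis of a space on which $\E(u)\leq\int u^*Wu$. Choose continuous functions $U_n\to U$ in $L_{2r'}$ and put $\rho_n=U_n^*U_n+n^{-1}I$. After passing to a subsequence, $\rho_n\to U^*U$ a.e. with a majorant in $L_{r'}$. Lemma \ref{balance} yields $A_n\geq0$ with $W_n=(A_n\rho_nA_n)^{r'-1}\in\mathcal M$.

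Testing $\mu_1(W_n)\leq1$ with constant vectors shows that $\int\tr W_n\leq N\alpha|\Sph^d|$. It follows that $(A_n)$ is bounded. Otherwise a subsequence of $A_n/\|A_n\|$ would converge to some $A_\infty\neq0$ with $\int\tr|UA_\infty|^{2r'-2}=0$, which is impossible because the columns of $U$ are linearly independent. So we may assume that $A_n\to A$. Let $\Phi=UA$. By dominated convergence $W_n\to|\Phi|^{2r'-2}=W'$ in $L_r$, and so $W'\in\mathcal M$.

Since $(2r'-2)r=2r'$, we have $\|W'\|_r^r=\int\tr|\Phi|^{2r'}=\int\tr\Phi W'\Phi^*$. Applying $\mu_1(W')\leq1$ to the columns of $\Phi^*$, we see that this is at most $\E(\Phi^*)=\E(\Phi)$. The second inequality in \eqref{eq:chain} holds because the columns of $\Phi$ lie in the span of those of $U$. The third is H\"older's inequality, since $\|\Phi\Phi^*\|_{r'}=\|W'\|_r^{r-1}$.
\end{proof}

We can now reduce \eqref{eq:goal} to a statement about a nonlinear equation. The replacement of $\Phi$ by $|\Phi|$ and $|\Phi^*|$ in the following proof is modelled on Lieb's argument for the Hubbard model \cite{Li3}.

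\begin{proposition}
\label{positive}
Let $N\geq1$, $r>p$ and $q=2r'-1$. There is a smooth function $f$ on $\Sph^d$, with values in the positive definite $N\times N$ matrices, such that
\begin{equation}
\label{eq:el}
Pf=f^q
\end{equation}
and such that $\|W\|_r\geq\|f^{q-1}\|_r$ for all $m$ and all $0\leq W\in L_r(\Sph^d,\C^{m\times m})$ with $\mu_N(W)\geq1$.
\end{proposition}

\begin{proof}
By weak compactness and lower semicontinuity, $\|\cdot\|_r$ attains its minimum over $\mathcal M$ at some $W$. By Lemma \ref{transpose}, this is also the minimum over all potentials with $\mu_N\geq1$.

We apply Lemma \ref{transpose} to the minimizer $W$ and obtain a square matrix function $\Phi$ and $W'=|\Phi|^{q-1}\in\mathcal M$. By minimality $\|W'\|_r=\|W\|_r$, and all four terms in \eqref{eq:chain} have the same value
$$
\Lambda=\int\tr|\Phi|^{q+1}=\int\tr|\Phi^*|^{q+1}.
$$
For matrices $R,R'\geq0$ one has $\tr RR'\leq\frac1r\tr R^r+\frac1{r'}\tr(R')^{r'}$, with equality only if $R^r=(R')^{r'}$; this follows from Young's inequality after expanding both matrices in their eigenbases. For $R=W$ and $R'=\Phi\Phi^*$ both sides have integral $\Lambda$. Hence $W=|\Phi^*|^{q-1}$. Since $\mu_1(W')=\mu_1(W)=1$, we conclude that
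\begin{equation}
\label{eq:twosides}
\E(|\Phi|)\geq\int\tr|\Phi|W'|\Phi|=\Lambda\,,\qquad
\E(|\Phi^*|)\geq\int\tr|\Phi^*|W|\Phi^*|=\Lambda \,.
\end{equation}

On the other hand, any two square matrices satisfy the Araki--Yamagami inequality \cite{ArYa} for the Hilbert--Schmidt norm,
$$
\big\||R|-|R'|\big\|_{\rm HS}^2+\big\||R^*|-|{R'}^*|\big\|_{\rm HS}^2\leq2\,\|R-R'\|_{\rm HS}^2 \,.
$$
(For Hermitian matrices this is seen by expanding in eigenbases. The general case follows by passing to $\left(\begin{smallmatrix}0&R^*\\R&0\end{smallmatrix}\right)$.) We apply it to $\tilde\Phi(x)$ and $\tilde\Phi(y)$, and express $\|(-\Delta)^{s/2}\tilde\Phi\|^2$ by the Gagliardo double integral if $s<1$, or by difference quotients if $s=1$. This shows that $|\Phi|,|\Phi^*|\in H^s$ and
$$
\E(|\Phi|)+\E(|\Phi^*|)\leq2\,\E(\Phi)=2\Lambda \,.
$$
So equality holds in \eqref{eq:twosides}. The columns of $f=|\Phi|$ are therefore null vectors of the non-negative form $P-W'$, which means that $Pf=W'f=f^q$. Moreover, $f^{q-1}=W'$ is a minimizer.

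It remains to prove smoothness and positivity. Since $f=GW'f$ with $W'\in L_r$ and $r>p$, iteration of \eqref{eq:smoothing} shows that $f$ is continuous. If $f(\omega)e=0$ for some $\omega\in\Sph^d$ and $e\in\C^N$, then $\int|\omega-\eta|^{-\lambda}e^*f(\eta)^qe\,d\eta=0$, so $fe\equiv0$. Thus $Z=\ker f(\omega)$ does not depend on $\omega$, and $W'$ is positive definite on $Z^\perp$. As $W'\in\mathcal M$, the equation $Pu=W'u$ has $N$ linearly independent solutions, and they take values in $Z^\perp$. Lemma \ref{nonvanishing} gives $N\leq\dim Z^\perp$, that is, $Z=\{0\}$. Finally, $R\mapsto R^q$ is smooth on the positive definite matrices, so $f$ is smooth by elliptic regularity.
\end{proof}

For the rest of this section $s=1$, and $\nabla$ and $\Delta$ refer to the round sphere and act entrywise. Indices refer to an orthonormal frame and repeated indices are summed. For scalar $f$, the following inequalities come from the identities of Obata \cite{Ob}, Gidas and Spruck \cite{GiSp} and Bidaut-V\'eron and V\'eron \cite{BiVe}; the one for $d=4$ also follows from the Chern--Gauss--Bonnet formula.

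\begin{lemma}[Matrix Obata inequalities]
\label{obata}
Let $f$ be a smooth function on $\Sph^d$ with values in the positive definite matrices, and put $b_i=f^{-1}\nabla_if$ and $h=f^{-1}\Delta f$. Then $\int\tr h=\int\tr b_ib_i$. Moreover,
\begin{align}
\int_{\Sph^3}\tr\big(h^2+3hb_ib_i-3b_ib_i\big)&\geq0\qquad\text{if }d=3\,,\label{eq:ob3}\\
\int_{\Sph^4}\tr\big(h^2-4b_ib_i\big)&\geq0\qquad\text{if }d=4\,.\label{eq:ob4}
\end{align}
\end{lemma}

\begin{proof}
Let $h_{ij}=f^{-1}\nabla_i\nabla_jf=h_{ji}$. Then $\nabla_ib_j=h_{ij}-b_ib_j$, and the first assertion follows by integrating $\nabla_i\tr b_i$. The matrices $b_i$ and $h_{ij}$ are simultaneously similar to the Hermitian matrices
$$
B_i=f^{-1/2}(\nabla_if)f^{-1/2}\,,\qquad H_{ij}=f^{-1/2}(\nabla_i\nabla_jf)f^{-1/2}\,,
$$
so traces of products may be computed with either family. We abbreviate
$$
C_1=\tr hb_ib_i\,,\quad C_2=\tr h_{ij}b_ib_j\,,\quad Q_1=\tr b_ib_ib_jb_j\,,\quad Q_2=\tr b_ib_jb_ib_j\,.
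$$
Note that $Q_1-Q_2=\frac12\sum_{i,j}\|[B_i,B_j]\|_{\rm HS}^2\geq0$.

The product rule and the cyclicity of the trace give
\begin{equation}
\label{eq:div1}
\nabla_i\tr(b_ib_jb_j)=(C_1-Q_1)+(C_2-Q_1)+(C_2-Q_2)\,.
\end{equation}
By the Ricci identity on the sphere,
$$
\nabla_ih_{ij}=-b_ih_{ij}+f^{-1}\nabla_j\Delta f+(d-1)b_j\,,\qquad \nabla_jh=-b_jh+f^{-1}\nabla_j\Delta f\,.
$$
Therefore
\begin{equation}
\label{eq:div2}
\nabla_i\tr(h_{ij}b_j-hb_i)=\tr h_{ij}h_{ij}-\tr h^2-2C_2+2C_1+(d-1)\tr b_ib_i \,.
\end{equation}
The right sides of \eqref{eq:div1} and \eqref{eq:div2} thus have integral zero.

For $\gamma\in\R$ consider the Hermitian matrices $Z_{ij}=H_{ij}-\frac\gamma2(B_iB_j+B_jB_i)$. They satisfy
$$
\tr Z_{ij}Z_{ij}=\tr h_{ij}h_{ij}-2\gamma C_2+\tfrac{\gamma^2}2(Q_1+Q_2)\,,\qquad
\tr Z_{ii}Z_{jj}=\tr h^2-2\gamma C_1+\gamma^2Q_1\,,
$$
and $\tr Z_{ij}Z_{ij}\geq\frac1d\tr Z_{ii}Z_{jj}$ by the Schwarz inequality. We integrate this, and eliminate $\tr h_{ij}h_{ij}$ by \eqref{eq:div2} and then $C_2$ by \eqref{eq:div1}. The result is
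\begin{align*}
0\leq\int_{\Sph^d}\Big[&\tfrac{d-1}d\tr h^2-(d-1)\tr b_ib_i+\big(\tfrac{d+2}d\gamma-3\big)C_1\\
&+\big(2-2\gamma+\tfrac{d-2}{2d}\gamma^2\big)Q_1+\big(1-\gamma+\tfrac12\gamma^2\big)Q_2\Big]\,.
\end{align*}
For $d=3$ and $\gamma=3$ the integrand is $\frac23\tr h^2-2\tr b_ib_i+2C_1-\frac52(Q_1-Q_2)$. For $d=4$ and $\gamma=2$ it is $\frac34\tr h^2-3\tr b_ib_i-(Q_1-Q_2)$. Since $Q_1\geq Q_2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{sphere} and Proposition \ref{positive} it suffices to show, for $r>d/2$ close to $d/2$, that every smooth positive definite $N\times N$ solution of \eqref{eq:el} satisfies
\begin{equation}
\label{eq:final}
\int_{\Sph^d}\tr\big(f^{q-1}\big)^r\geq N\alpha^r|\Sph^d| \,.
\end{equation}
In the notation of Lemma \ref{obata}, equation \eqref{eq:el} reads $h=\alpha-f^{q-1}$.

Let $d=4$, so that $\alpha=2$. By Lemma \ref{obata},
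$$
\int\tr\big(f^{q-1}\big)^2=\int\tr(2-h)^2=4N|\Sph^4|+\int\tr(h^2-4b_ib_i)\geq4N|\Sph^4| \,.
$$
Since $r>2$, Jensen's inequality gives \eqref{eq:final}.

Let $d=3$, so that $\alpha=3/4$. We take $3/2<r\leq5/3$, which means $4\leq q<5$. Using $\int\tr h=\int\tr b_ib_i$ and integrating by parts, we find
\begin{align*}
\int\tr h^2&=\tfrac34\int\tr b_ib_i+\int\tr\nabla_i(f^{q-2})\nabla_if\,,\\
3\int\tr hb_ib_i&=\tfrac94\int\tr b_ib_i-3\int\tr f^{q-1}B_iB_i \,.
\end{align*}
Hence \eqref{eq:ob3} becomes
\begin{equation}
\label{eq:three}
\int\tr\nabla_i(f^{q-2})\nabla_if\geq3\int\tr f^{q-1}B_iB_i \,.
\end{equation}
At a given point we use an eigenbasis of $f$, with eigenvalues $t_k>0$. Then
\begin{align*}
\tr\nabla_i(f^{q-2})\nabla_if&=\sum_{i,k,l}\frac{t_k^{q-2}-t_l^{q-2}}{t_k-t_l}\,t_kt_l\,|(B_i)_{kl}|^2\,,\\
\tr f^{q-1}B_iB_i&=\sum_{i,k,l}\frac{t_k^{q-1}+t_l^{q-1}}2\,|(B_i)_{kl}|^2\,,
\end{align*}
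where the quotient is read as a derivative if $t_k=t_l$. Since $t\mapsto t^{q-3}$ is convex,
$$
\frac{t_k^{q-2}-t_l^{q-2}}{t_k-t_l}\,t_kt_l\leq(q-2)\,\frac{t_k^{q-2}t_l+t_kt_l^{q-2}}2\leq(q-2)\,\frac{t_k^{q-1}+t_l^{q-1}}2 \,.
$$
So the left side of \eqref{eq:three} is at most $(q-2)\int\tr f^{q-1}B_iB_i$. As $q-2<3$, all $B_i$ vanish and $f$ is constant. Then $f^{q-1}=\alpha I$, and \eqref{eq:final} holds with equality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Generalizations}\label{sec:gen}

\subsection{Fractional powers of the Laplacian}

\begin{theorem}
\label{frac}
Let $d\in\{1,2,3\}$ and $d/6\leq s\leq d/4$. Then for every operator-valued potential $V$,
$$
N(0,(-\Delta)^s+V)\leq L^{(1)}_{d,s}\int_{\R^d}\tr V(x)_-^{d/2s}\,dx \,.
$$
The constant is optimal, already for $\mathcal G=\C$.
\end{theorem}

For $\sqrt{-\Delta}$ the constant is $1/\pi$ if $d=2$ and $1/(2\pi^2)\approx0.051$ if $d=3$. The latter replaces the constant $0.103$ in Daubechies' inequality \cite{Da}. As in Corollary \ref{cwikel}, the theorem gives the sharp form of Cwikel's estimate for $f(X)(-\Delta)^{-s/2}$.

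In place of Lemma \ref{obata} we use moving planes \cite{GiNiNi}, in the direct form of Chen, Li and Li \cite{ChLiLi}. The map $R\mapsto R^q$ is not operator monotone for $q>1$, but a weaker property suffices. If $2\leq q\leq3$, then
\begin{equation}
\label{eq:quasi}
0<R\leq R'\ \text{ and }\ Re=R'e\qquad\text{imply}\qquad e^*R^qe\leq e^*(R')^qe \,.
\end{equation}
Indeed, $e^*R^qe=(Re)^*R^{q-2}(Re)$, and $R^{q-2}\leq(R')^{q-2}$ by the L\"owner--Heinz theorem.

\begin{lemma}
\label{planes}
Let $0<s<\min\{1,d/2\}$, $2\leq q\leq3$ and $q<(d+2s)/(d-2s)$. Then every smooth positive definite solution of $Pf=f^q$ on $\Sph^d$ is constant.
\end{lemma}

\begin{proof}
Choose any pole and let $v=\tilde f$. Then $C^{-1}J^{\lambda/2}\leq v\leq CJ^{\lambda/2}$ and
$$
(-\Delta)^sv=J^\tau v^q\,,\qquad\tau=2s-(q-1)\lambda/2>0 \,.
$$
For $t\geq0$ let $\Sigma_t=\{x_1>t\}$, $x^t=(2t-x_1,x_2,\ldots,x_d)$ and $D_t(x)=v(x^t)-v(x)$. Let $m_t\geq0$ be the smallest number such that $D_t\geq-m_t$ on $\Sigma_t$.

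Suppose that $x\in\Sigma_t$ and a unit vector $e$ satisfy $D_t(x)e=-m_te$. The scalar function $\phi=e^*D_te$ is odd under $y\mapsto y^t$, and it attains its minimum $-m_t$ over $\Sigma_t$ at $x$. With $\kappa(z)=c_{d,s}|z|^{-d-2s}$ the kernel of the singular integral representing $(-\Delta)^s$, we get
\begin{align*}
(-\Delta)^s\phi(x)&=\int_{\Sigma_t}(\phi(x)-\phi(y))\big(\kappa(x-y)-\kappa(x-y^t)\big)\,dy+2\phi(x)\int_{\Sigma_t}\kappa(x-y^t)\,dy\\
&\leq-c_1m_t(x_1-t)^{-2s} \,.
\end{align*}
On the other hand, \eqref{eq:quasi} applies to $R=v(x)$ and $R'=v(x^t)+m_t$, and gives
$$
e^*\big(v(x^t)^q-v(x)^q\big)e\geq e^*\big(v(x^t)^q-(R')^q\big)e\geq-q\,m_t\|R'\|^{q-1} \,.
$$
The ratio of any two eigenvalues of $R'$ is at most $C^2$, and $e^*R'e=e^*v(x)e$. Hence $\|R'\|\leq C^3J(x)^{\lambda/2}$. Inserting these bounds into the equation for $v$ yields
\begin{equation}
\label{eq:touch}
c_1m_t(x_1-t)^{-2s}+\big(J(x^t)^\tau-J(x)^\tau\big)\,e^*v(x^t)^qe\leq c_2\,m_tJ(x)^{2s} \,,
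\end{equation}
with $c_1,c_2>0$ independent of $t$ and $x$. The second term on the left is non-negative, and it is positive if $t>0$.

If $m_t>0$, then such $x$ and $e$ exist, because $D_t$ vanishes on $\partial\Sigma_t$ and at infinity. In this case \eqref{eq:touch} gives $x_1-t\geq c_3(1+|x|^2)$ with $c_3>0$. Since $x_1-t\leq|x|$, it follows that
\begin{equation}
\label{eq:confined}
t<|x|\leq1/c_3\,,\qquad x_1-t\geq c_3 \,.
\end{equation}

Suppose that $m_t>0$ for some $t>0$, and let $t_*$ be the supremum of all such $t$. It is finite by \eqref{eq:confined}, and $m_{t_*}=0$ by continuity. Take $t_n\to t_*$ with $m_{t_n}>0$, and corresponding points $x^{(n)}$ and vectors $e_n$. By \eqref{eq:confined}, a subsequence converges to a point $x\in\Sigma_{t_*}$ and a unit vector $e$ with $e^*D_{t_*}(x)e\leq0$. Since $D_{t_*}(x)\geq0$, this means $D_{t_*}(x)e=0$. But then \eqref{eq:touch} with $m_{t_*}=0$ is violated.

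Thus $D_t\geq0$ on $\Sigma_t$ for all $t>0$, and so also for $t=0$. Reversing the $x_1$-axis we obtain $D_0=0$. Since the pole and the axis are arbitrary, $f$ is invariant under all reflections of $\Sph^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
First let $d/6<s\leq d/4$. Then \eqref{eq:range} holds and $2<(d+2s)/(d-2s)\leq3$. For $r>p$ close to $p$, the exponent $q=2r'-1$ satisfies the hypotheses of Lemma \ref{planes}. So the function $f$ of Proposition \ref{positive} is constant, and $f^{q-1}=\alpha I$. This proves \eqref{eq:goal}, and Lemma \ref{sphere} gives the theorem.

Now let $s=d/6$. As in the proof of Lemma \ref{sphere}, we may assume that $V$ is a bounded, compactly supported matrix potential and that $(-\Delta)^s+V$ is negative definite on an $N$-dimensional space of $C_c^\infty$ functions. The same then holds for $(-\Delta)^{s'}+V$ with $s'>s$ close to $s$. We apply the inequality for $s'$ and let $s'\downarrow s$. Optimality follows from the same example as before.
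\end{proof}

\subsection{Higher dimensions}

Since Theorem \ref{main} holds for operator-valued potentials, it can be lifted in the dimension by the method of Laptev and Weidl \cite{LaWe}, which was first applied to the CLR inequality in \cite{Hu}.

\begin{theorem}
\label{high}
Let $d\geq4$. Then for every operator-valued potential $V$,
$$
N(0,-\Delta+V)\leq3\,L_d^\cl\int_{\R^d}\tr V(x)_-^{d/2}\,dx \,.
$$
\end{theorem}

For $d\geq5$, the best previous bound \cite{CaRi} has in place of $3$ a factor that decreases from $5.888$ at $d=5$ to about $5.343$ as $d\to\infty$.

\begin{proof}
For $d=4$ this is Theorem \ref{main}, since $L_4^\cl=1/(32\pi^2)$. For $d\geq5$ write $x=(x',x'')\in\R^4\times\R^{n}$ with $n=d-4$, and let $\mathcal W(x')=(-\Delta_{x''}-V(x',\cdot)_-)_-$, an operator on $L_2(\R^n,\mathcal G)$. Then $-\Delta+V\geq-\Delta_{x'}-\mathcal W$, and Theorem \ref{main} gives
$$
N(0,-\Delta+V)\leq3L_4^\cl\int_{\R^4}\Tr\mathcal W(x')^2\,dx' \,.
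$$
The sharp Lieb--Thirring inequality for operator-valued potentials \cite{LaWe}, with exponent $2$, states that
$$
\Tr\mathcal W(x')^2\leq\frac{2}{(4\pi)^{n/2}\,\Gamma(3+n/2)}\int_{\R^n}\tr V(x',x'')_-^{2+n/2}\,dx'' \,.
$$
The product of this constant and $L_4^\cl$ is $(4\pi)^{-d/2}/\Gamma(1+d/2)=L_d^\cl$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Concluding remarks}\label{sec:concl}

\subsection{Conformal eigenvalues of the sphere}

Let $\lambda_k(g)$ be the $k$-th eigenvalue of the conformal Laplacian of a metric $g$. Let $\Lambda_k(\Sph^d)$ be the infimum of $\lambda_k(g)\operatorname{Vol}(g)^{2/d}$ over all $g$ conformal to the round metric $g_0$. These invariants were introduced by Ammann and Humbert \cite{AmHu}, and their growth in $k$ is studied by Humbert, Petrides and Premoselli \cite{HuPePr}. We obtain
$$
\Lambda_k(\Sph^d)=k^{2/d}\,\frac{d(d-2)}4\,|\Sph^d|^{2/d}\qquad\text{for all }k\geq1\text{ and }d=3,4 \,.
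$$
Indeed, if $g=\beta g_0$, then $W=\lambda_k(g)\beta$ has $\mu_k(W)=1$, and \eqref{eq:goal} with $r\downarrow d/2$ gives the lower bound. The upper bound follows from the subadditivity of $k\mapsto\Lambda_k(\Sph^d)^{d/2}$; see \cite[(1.6)]{HuPePr}.

\subsection{Rumin's inequality}

The main estimate in \cite{Fr} bounds $\Tr(K^*K-\mu)_+$ for $K=f(X)g(-i\nabla)$, and it is dual to an inequality of Rumin. We do not determine the optimal constant in that estimate, and it would not yield Theorem \ref{main}. By the semi-classical bound in \cite[Section 4]{Fr}, that route gives at best $(d/(d-2))^{d/2}L_d^\cl$ in \eqref{eq:clr}. This is $5.196\,L_3^\cl$ for $d=3$ and $4L_4^\cl$ for $d=4$.

\subsection{The remaining cases}

The proof of Lemma \ref{nonvanishing} rests on the fact that $|x-y|^{d-2s}$ is conditionally negative definite, which is false for $d-2s>2$. Some restriction of this kind is necessary. For $s=1$, the constant potential $W=d(d+2)/4$ on $\Sph^d$ has $\mu_{d+2}(W)=1$. So the equality $L_{d,1}=L_{d,1}^{(1)}$ requires
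$$
\left(\frac{d+2}{d-2}\right)^{d/2}\geq d+2 \,,
$$
which fails for $d\geq7$ and is an equality for $d=6$. This is the example of \cite{GlGrMa}. The conjecture of Lieb and Thirring remains open for $d=5$ and $d=6$. There it predicts the factors $2.203$ and $5/3$, where Theorem \ref{high} gives $3$.

For the fractional powers that satisfy \eqref{eq:range} but are not covered by Theorem \ref{frac}, Proposition \ref{positive} still holds. The only missing step is inequality \eqref{eq:final} for positive definite solutions of $Pf=f^q$ with $q<2$ or $q>3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{HKRV}

\bibitem[AH]{AmHu} B. Ammann, E. Humbert, \textit{The second Yamabe invariant}. J. Funct. Anal. \textbf{235} (2006), 377--412.

\bibitem[AY]{ArYa} H. Araki, S. Yamagami, \textit{An inequality for Hilbert--Schmidt norm}. Comm. Math. Phys. \textbf{81} (1981), 89--96.

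\bibitem[Be]{Be} W. Beckner, \textit{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}. Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem[BV]{BiVe} M.-F. Bidaut-V\'eron, L. V\'eron, \textit{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}. Invent. Math. \textbf{106} (1991), 489--539.

\bibitem[CR]{CaRi} T. Carvalho Corso, T. Ried, \textit{On a variational problem related to the Cwikel--Lieb--Rozenblum and Lieb--Thirring inequalities}. arXiv:2403.04347.

\bibitem[CLL]{ChLiLi} W. Chen, C. Li, Y. Li, \textit{A direct method of moving planes for the fractional Laplacian}. Adv. Math. \textbf{308} (2017), 404--437.

\bibitem[Cw]{Cw} M. Cwikel, \textit{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}. Ann. of Math. \textbf{106} (1977), 93--100.

\bibitem[Da]{Da} I. Daubechies, \textit{An uncertainty principle for fermions with generalized kinetic energy}. Comm. Math. Phys. \textbf{90} (1983), 511--520.

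\bibitem[Fr]{Fr} R. L. Frank, \textit{Cwikel's theorem and the CLR inequality}. J. Spectr. Theory \textbf{4} (2014), 1--21. arXiv:1206.3325.

\bibitem[FGL]{FrGoLe} R. L. Frank, D. Gontier, M. Lewin, \textit{Optimizers for the finite-rank Lieb--Thirring inequality}. arXiv:2109.05984.

\bibitem[FI]{FrIv} R. L. Frank, P. Ivanisvili, \textit{The sharp Lieb--Thirring inequality in two dimensions at small exponents}. arXiv:2612.36743.

\bibitem[FLS]{FrLiSe} R. L. Frank, E. H. Lieb, R. Seiringer, \textit{Number of bound states of Schr\"odinger operators with matrix-valued potentials}. Lett. Math. Phys. \textbf{82} (2007), 107--116.

\bibitem[GNN]{GiNiNi} B. Gidas, W.-M. Ni, L. Nirenberg, \textit{Symmetry and related properties via the maximum principle}. Comm. Math. Phys. \textbf{68} (1979), 209--243.

\bibitem[GS]{GiSp} B. Gidas, J. Spruck, \textit{Global and local behavior of positive solutions of nonlinear elliptic equations}. Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

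\bibitem[GGM]{GlGrMa} V. Glaser, H. Grosse, A. Martin, \textit{Bounds on the number of eigenvalues of the Schr\"odinger operator}. Comm. Math. Phys. \textbf{59} (1978), 197--212.

\bibitem[HPP]{HuPePr} E. Humbert, R. Petrides, B. Premoselli, \textit{A Weyl law for conformal eigenvalues and Cwikel--Lieb--Rozenblum inequalities on manifolds}. arXiv:2612.12858.

\bibitem[Hu]{Hu} D. Hundertmark, \textit{On the number of bound states for Schr\"odinger operators with operator-valued potentials}. Ark. Mat. \textbf{40} (2002), 73--87.

\bibitem[HKRV]{HuKuRiVu} D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter, \textit{Cwikel's bound reloaded}. Invent. Math. \textbf{231} (2023), 111--167.

\bibitem[LW]{LaWe} A. Laptev, T. Weidl, \textit{Sharp Lieb--Thirring inequalities in high dimensions}. Acta Math. \textbf{184} (2000), 87--111.

\bibitem[Le]{Le} D. R. Lewis, \textit{Finite dimensional subspaces of $L_p$}. Studia Math. \textbf{63} (1978), 207--212.

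\bibitem[L1]{Li1} E. H. Lieb, \textit{Bounds on the eigenvalues of the Laplace and Schroedinger operators}. Bull. Amer. Math. Soc. \textbf{82} (1976), 751--753.

\bibitem[L2]{Li2} E. H. Lieb, \textit{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}. Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem[L3]{Li3} E. H. Lieb, \textit{Two theorems on the Hubbard model}. Phys. Rev. Lett. \textbf{62} (1989), 1201--1204.

\bibitem[LT]{LiTh} E. H. Lieb, W. Thirring, \textit{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}. In: Studies in Mathematical Physics, Princeton Univ. Press, 1976, 269--303.

\bibitem[Ob]{Ob} M. Obata, \textit{The conjectures on conformal transformations of Riemannian manifolds}. J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem[O1]{OA1} OpenAI, \textit{Sharp one-dimensional Lieb--Thirring constants}. Preprint (2026), github.com/openai/math.

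\bibitem[O2]{OA2} OpenAI, \textit{Sharp one-dimensional Lieb--Thirring inequalities for matrix potentials}. Preprint (2026), github.com/openai/math.

\bibitem[RS]{ReSc} L. Read, M. R. Schulz, \textit{The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues}. arXiv:2609.10478.

\bibitem[Ro]{Ro} G. V. Rozenblum, \textit{Distribution of the discrete spectrum of singular differential operators}. Soviet Math. Dokl. \textbf{13} (1972), 245--249.

\bibitem[Ru]{Ru} M. Rumin, \textit{Spectral density and Sobolev inequalities for pure and mixed states}. Geom. Funct. Anal. \textbf{20} (2010), 817--844.

\end{thebibliography}

\end{document}
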